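\documentclass[11pt, reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pexp}{p_{\mathrm{exp}}}
\newcommand{\pconn}{p_{\mathrm{conn}}}
\newcommand{\lr}{\leftrightarrow}

\title{\bf Sharpness of connectivity decay in percolation}
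\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rate at which connection probabilities decay in Bernoulli bond percolation, in regimes where infinite clusters are present and the classical sharpness theorem does not apply. Our results are as follows:
\begin{itemize}
\item On every connected, locally finite graph, if the two-point function tends to zero uniformly in the distance at some parameter, then it decays exponentially at every smaller parameter. Thus there is never a phase of slow decay above Schonmann's threshold $\pexp$.
\item The two-point function decays exponentially for all $p<p_u$ on every product of two infinite transitive graphs, and on every Cayley graph of a direct product of two infinite groups.
\item On every nonamenable unimodular transitive graph, non-uniqueness of the infinite cluster forces exponential decay of connection probabilities along a random walk. This identifies a threshold of Ab\'ert, Fr\k{a}czyk, and Hayes with $p_u$.
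\end{itemize}
The first result is proved by counting pivotal edges. The other two draw on the \emph{relativization} method of Hutchcroft and Pan, in which one studies the partition that percolation induces on a distinguished subset of the graph. We take this subset to be a subgroup and a forest inside the infinite clusters, respectively.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite graph with graph metric $d$ and a fixed vertex $o$. In \textbf{Bernoulli bond percolation} each edge is \textbf{open} with probability $p$ and \textbf{closed} otherwise, independently of all other edges. We write $G_p$ for the open subgraph, $\P_p$ for its law, and $K_x$ for the \textbf{cluster} of $x$, that is, its connected component in $G_p$. The \textbf{two-point function} is $\tau_p(x,y):=\P_p(x\lr y)$. When $G$ is transitive, there are no infinite clusters below the \textbf{critical parameter} $p_c$, infinitely many between $p_c$ and the \textbf{uniqueness threshold} $p_u$, and exactly one above $p_u$ \cite{HPS}.

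On a transitive graph, the two-point function decays exponentially for $p<p_c$ by the sharpness of the phase transition \cite{AB,Men}, and is bounded away from zero for $p>p_u$. Its behaviour in between is much less well understood. To discuss it, let
\[
M_p(r):=\sup\{\tau_p(x,y): d(x,y)\geq r\}
\]
and define the thresholds for \textbf{exponential decay} and \textbf{uniform decay} of connectivity by
\begin{align*}
\pexp=\pexp(G)&:=\sup\Bigl\{p\in[0,1]: \limsup_{r\to\infty} M_p(r)^{1/r}<1\Bigr\},\\
\pconn=\pconn(G)&:=\sup\Bigl\{p\in[0,1]: \lim_{r\to\infty} M_p(r)=0\Bigr\}.
\end{align*}
Every transitive graph satisfies
\[
p_c\leq \pexp\leq \pconn\leq p_u.
\]
The problem of comparing these thresholds goes back to Schonmann \cite{Sch01}, who introduced $\pexp$; see Section 3 of that paper and the open problems posed there. Lyons and Schramm \cite{LS} observed that the last inequality can be strict. Indeed, the standard Cayley graph of $\Z^2*\Z_2$ has $p_u=1$, but contains a copy of $\Z^2$ on which $\tau_p$ is bounded below once $p>1/2$. As far as we know it has remained open, even for Cayley graphs, whether the middle inequality can be strict: \emph{can connection probabilities tend to zero more slowly than exponentially throughout an interval of parameters?} The classical proofs of sharpness do not address this question, since they begin from the finiteness of clusters, which fails above $p_c$.

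Most known results on exponential decay above $p_c$ go through the threshold $p_{2\to2}$ for $\tau_p$ to define a bounded operator on $\ell^2(V)$. Hutchcroft \cite{HutL2} proved that $p_{2\to2}\leq\pexp$. A recent preprint of OpenAI \cite{OAI} proves that $p_c<p_{2\to2}$ on every nonamenable quasi-transitive graph, so that exponential decay always persists some way into the non-uniqueness phase. Hutchcroft and Pan \cite{HP2} proved that $p_{2\to2}=p_u$ for the product of a regular tree with an infinite amenable Cayley graph and for the lamplighter on the tree, using the radial symmetry of the tree. Operator bounds cannot locate $\pexp$ in general, however, since $p_{2\to2}<\pexp$ already for the $3$-regular tree. By different methods, Schonmann \cite{Sch02} proved that $\pexp=p_u$ for one-ended, nonamenable, transitive planar graphs.

Our main theorem answers the question for all graphs. It requires neither symmetry nor a bound on the degrees.

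\begin{theorem}[Sharpness of connectivity decay]\label{thm:sharp}
Let $G$ be an infinite, connected, locally finite graph. Then $\pexp(G)=\pconn(G)$. Moreover,
\begin{equation}\label{eq:meanfield}
\lim_{r\to\infty}M_p(r)\geq \frac{1}{162}(p-\pexp)^2\qquad\text{for every $p\geq\pexp$.}
\end{equation}
\end{theorem}

The exponent $2$ is best possible: on high-dimensional hypercubic lattices the left side of \eqref{eq:meanfield} is the square of the density of the infinite cluster, which is of order $(p-p_c)^2$ \cite{BA,HS}.

\subsection{Relativization}

In \cite{HP}, Hutchcroft and Pan studied percolation on a Cayley graph through the partition it induces on a subgroup, or on a random set such as the trace of a random walk. A central insight of that work is that this partition may be \emph{subcritical} even though the ambient clusters are infinite, and that it then obeys its own versions of the classical theorems. For example, they show on an arbitrary graph that if the intersections $|K_x\cap A|$ with a set $A$ are tight, uniformly in $x$, then they have exponential tails at all smaller parameters \cite[Proposition 5.1]{HP}. Theorem~\ref{thm:sharp} resembles this statement in form, and in our other results we apply their point of view to subgroups and to forests.

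\medskip
\noindent\textbf{Pivotal edges of a connection.}
Given an open path from $x$ to $y$, the clusters of the remaining edges induce a partition of the vertices of the path. An edge of the path is pivotal for $x\lr y$ exactly when no class of this partition has vertices on both sides of it. The pivotal edges cut the connection into pieces, called \emph{sausages} in Menshikov's proof of sharpness \cite{Men}, \cite[Section 5.2]{Gri}. We prove Theorem~\ref{thm:sharp} by showing that this one-dimensional structure is subcritical whenever $p<\pconn$, in the sense that the expected number of pivotal edges grows linearly in $d(x,y)$. Since the path is not independent of the configuration, the ghost-field argument of \cite{HP} does not apply. We use a resampling inequality, Lemma~\ref{lem:key}, which controls sausages using \emph{point-to-point} connection probabilities where Menshikov uses the probability of reaching a sphere.

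\medskip
\noindent\textbf{Relativizing to a subgroup.}
Theorem~\ref{thm:sharp} reduces exponential decay to a qualitative statement, and this statement can be passed between a group and its subgroups.

\begin{defn}
Let $H$ be a subgroup of $\Aut(G)$ whose orbit $Ho$ is infinite. We define the \textbf{relative thresholds}
\begin{align*}
\pconn(H;G)&:=\sup\{p: \tau_p(o,x)\to0\text{ as $x\to\infty$ in $Ho$}\},\\
p_u(H;G)&:=\inf\Bigl\{p:\inf_{x\in Ho}\tau_p(o,x)>0\Bigr\}.
\end{align*}
\end{defn}

When $G$ is a Cayley graph of a group containing $H$, the second quantity is the relative uniqueness threshold of Hutchcroft and Pan \cite[Theorem 1.4]{HP}. They proved that it does not change on passing to an infinite normal subgroup, and indeed under much weaker normality conditions \cite[Propositions 1.9 and 1.10]{HP}. We show that uniform decay is also determined by any infinite normal subgroup.

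\begin{prop}[Co-heredity]\label{prop:coheredity}
Let $H_1\subseteq H_2$ be subgroups of $\Aut(G)$ with infinite orbits. If $H_1$ is normal in $H_2$ then $\pconn(H_1;G)=\pconn(H_2;G)$ and $p_u(H_1;G)=p_u(H_2;G)$.
\end{prop}

Recall that a subgroup of $\Gamma$ is \textbf{subnormal} if it is joined to $\Gamma$ by a finite chain of subgroups, each normal in the next.

\begin{theorem}[Exponential decay up to $p_u$]\label{thm:products}
Let $\Gamma\subseteq\Aut(G)$ be transitive, and suppose that $\Gamma$ has subnormal subgroups $A$ and $B$ with infinite orbits such that $ab=ba$ for all $a\in A$ and $b\in B$. Then $\pexp(G)=p_u(G)$.
\end{theorem}

\begin{corollary}\label{cor:examples}
The two-point function decays exponentially for every $p<p_u$ on the following graphs:
\begin{enumerate}
\item Cartesian products $G_1\times G_2$ of infinite, connected, locally finite, transitive graphs.
\item All Cayley graphs of $\Gamma_1\times\Gamma_2$, where $\Gamma_1$ and $\Gamma_2$ are infinite and finitely generated.
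\item All Cayley graphs of $L\wr\Gamma_1$, where $L$ is non-trivial, $\Gamma_1$ is infinite, and both are finitely generated.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first two items take $A$ and $B$ to be the factors of $\Aut(G_1)\times\Aut(G_2)$ and of $\Gamma_1\times\Gamma_2$ respectively. For the third, partition $\Gamma_1$ into two infinite sets and let $A$ and $B$ be the groups of lamp configurations supported on these sets. Both are normal in $\bigoplus_{\Gamma_1}L$, which is normal in $L\wr\Gamma_1$.
\end{proof}

Note that no amenability assumption is made on either factor, and that the generating set in item~2 need not respect the product structure.

\subsection{Decay along a random walk}

The example of $\Z^2*\Z_2$ shows that $\pexp=p_u$ cannot hold in general. This is not just an effect of having infinitely many ends.

\begin{prop}\label{prop:example}
There is a Cayley graph of a one-ended, finitely presented group with $\pexp\leq1/2$ and $p_u\geq3/4$.
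\end{prop}

One can still ask for exponential decay in \emph{typical} directions. Let $G$ be transitive, let $(Z_n)_{n\geq0}$ be simple random walk on $G$ started at $o$, and set
\[
\rho_p:=\lim_{n\to\infty}\E[\tau_p(Z_0,Z_n)]^{1/n}=\sup_{n\geq1}\E[\tau_p(Z_0,Z_n)]^{1/n},
\]
where the equality follows from the Harris-FKG inequality and Fekete's lemma. This is the (annealed) \textbf{co-spectral radius} of Ab\'ert, Fr\k{a}czyk, and Hayes \cite{AFH}, who introduced the threshold $p_{cK}:=\inf\{p:\rho_p=1\}$ and showed that $p_{cK}\leq p_u$.

Suppose that $G$ is nonamenable and unimodular. Schramm proved that $\rho_p<1$ when all clusters are finite; see \cite{Koz}. When there are infinitely many infinite clusters, Lyons and Schramm \cite{LS} proved that the walk spends a zero proportion of its time in each cluster, and Hutchcroft and Pan \cite[Theorem 7.1]{HP} proved that it visits each cluster finitely often. These last two results hold for all insertion-tolerant invariant percolation processes, but give no rate. By relativizing to a nonamenable forest inside the infinite clusters, we obtain an exponential rate for Bernoulli percolation.

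\begin{theorem}[Non-uniqueness implies a spectral gap]\label{thm:gap}
Let $G$ be a connected, locally finite, nonamenable, unimodular transitive graph and let $p\in[0,1]$. Then $\rho_p=1$ if and only if $G_p$ has a unique infinite cluster a.s. In particular, $p_{cK}=p_u$.
\end{theorem}

\begin{remark}
Since $\min\{\tau_p(x,y):d(x,y)\leq n\}\leq\rho_p^n$, Theorem~\ref{thm:gap} shows that the \emph{smallest} connection probability at distance at most $n$ is either bounded below or exponentially small. It is therefore a counterpart to Theorem~\ref{thm:sharp}, which concerns the largest connection probabilities. The theorem also applies at $p_u$ itself. The function $p\mapsto\rho_p$ is a supremum of increasing left-continuous functions, and so is increasing and left-continuous. Hence there is non-uniqueness at $p_u$ if and only if $\sup_{p<p_u}\rho_p<1$.
\end{remark}

\noindent\textbf{Organization.}
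Section~\ref{sec:background} collects the results we use from the literature. We prove Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}, and Proposition~\ref{prop:coheredity} and Theorem~\ref{thm:products} in Section~\ref{sec:subgroups}. Section~\ref{sec:gap}, which is independent of these two sections, contains the proof of Theorem~\ref{thm:gap}. The example of Proposition~\ref{prop:example} is constructed in Section~\ref{sec:example}.

\section{Background}\label{sec:background}

\subsection{Correlation inequalities and Russo's formula}

We use the Harris-FKG and BK inequalities freely; see \cite[Chapter 2]{Gri}. The first gives $\tau_p(x,z)\geq\tau_p(x,y)\tau_p(y,z)$. The second shows that, in any graph, the probability that two vertices are joined by two edge-disjoint open paths is at most the square of the probability that they are connected.

For a finite connected subgraph $\Lambda$ of $G$, we write $\P_p^\Lambda$, $\E_p^\Lambda$, and $\tau_p^\Lambda$ for probabilities, expectations, and the two-point function of percolation on $\Lambda$. Distances and the function $M_p$ \emph{always refer to $G$}. On the event $x\lr y$, an open edge is \textbf{pivotal} if closing it disconnects $x$ from $y$, and we write $N$ for the number of such edges. Russo's formula gives
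\begin{equation}\label{eq:russo}
\frac{d}{dp}\log\tau_p^\Lambda(x,y)=\frac1p\,\E_p^\Lambda[N\mid x\lr y]\geq \E_p^\Lambda[N\mid x\lr y]
\end{equation}
for $0<p\leq1$. Also, $\tau_p^\Lambda(x,y)$ increases to $\tau_p(x,y)$ as $\Lambda$ increases to $G$.

The following theorem is due to Lyons and Schramm \cite{LS} in the unimodular case and to Tang \cite{Tang} in general.

\begin{theorem}\label{thm:LRO}
If $G$ is transitive then $p_u(G)=\inf\{p:\inf_{x\in V}\tau_p(o,x)>0\}$.
\end{theorem}

\subsection{Unimodular transitive graphs}

A transitive graph is \textbf{unimodular} if it satisfies the \textbf{mass-transport principle}: $\sum_x m(o,x)=\sum_x m(x,o)$ for every $m:V^2\to[0,\infty]$ invariant under the diagonal action of $\Aut(G)$. Every Cayley graph is unimodular; see \cite[Chapter 8]{LP}. The \textbf{Cheeger constant} of a graph is the infimum of $|\partial_E S|/|S|$ over finite non-empty sets of vertices $S$, where $\partial_E S$ is the set of edges with exactly one endpoint in $S$. A graph of bounded degree is \textbf{nonamenable} if this constant is positive.

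The next two theorems are needed only in Section~\ref{sec:gap}. The first is the cluster repulsion theorem of Tim\'ar \cite{Tim}, in the form given in \cite[Corollary 4.3]{HP}. The second is due to Benjamini, Lyons, and Schramm \cite[Theorem 3.10]{BLS}.

\begin{theorem}\label{thm:repulsion}
Let $G$ be a unimodular transitive graph and let $p\in[0,1]$. Then a.s.\ any two distinct clusters $K,K'$ of $G_p$ satisfy $|\{x\in K:d(x,K')\leq r\}|<\infty$ for all $r<\infty$.
\end{theorem}

\begin{theorem}\label{thm:BLS}
Let $G$ be a nonamenable unimodular transitive graph and suppose that $G_p$ has infinite clusters a.s. Then, on a larger probability space, there is a random forest $\eta\subseteq G_p$ that is a.s.\ non-empty and has positive Cheeger constant, such that the law of $(G_p,\eta)$ is $\Aut(G)$-invariant.
\end{theorem}

\section{Sharpness of connectivity decay}\label{sec:sharp}

In this section we prove Theorem~\ref{thm:sharp}. The proof has two steps. The first upgrades smallness of $M_q$ to stretched-exponential decay, and the second upgrades sufficiently fast polynomial decay to exponential decay.

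\begin{prop}\label{prop:stretched}
Let $k\geq1$ be an integer, let $q\in(0,1]$, and suppose that $M_q(r_0)\leq1/(2k^2)$ for some $r_0\geq1$. Then for each $0<p<q-8/k$ there exists $c>0$ such that $M_p(r)\leq\exp(-cr^{1/5})$ for all sufficiently large $r$.
\end{prop}

\begin{prop}\label{prop:linear}
Let $q\in(0,1]$ and suppose that $\sum_{s\geq1}s^4M_q(s)<\infty$. Then there exists $c>0$ such that
\[
\E_p^\Lambda[N\mid x\lr y]\geq c\,d(x,y)-1
\]
for every $0<p\leq q$, every finite connected subgraph $\Lambda$ of $G$, and all vertices $x,y$ of $\Lambda$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} given Propositions~\ref{prop:stretched} and~\ref{prop:linear}]
We claim that if $0<p<q\leq1$ and $\lim_rM_q(r)<(q-p)^2/162$, then $M_p$ decays exponentially. Let $k=\lfloor8/(q-p)\rfloor+1$, so that $p<q-8/k$ and $k\leq9/(q-p)$. Then $M_q(r_0)\leq1/(2k^2)$ for some $r_0\geq1$. Choose $p'\in(p,q-8/k)$. By Proposition~\ref{prop:stretched}, the hypothesis of Proposition~\ref{prop:linear} holds at $p'$. Integrating \eqref{eq:russo} from $p$ to $p'$ and letting $\Lambda$ increase to $G$ gives
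\[
\tau_p(x,y)\leq\exp\bigl[-(p'-p)(c\,d(x,y)-1)\bigr]\tau_{p'}(x,y)
\]
for all $x,y\in V$, which proves the claim.

It follows that $\lim_rM_q(r)\geq(q-p)^2/162$ whenever $\pexp<p<q$, and letting $p\downarrow\pexp$ gives \eqref{eq:meanfield}. In particular $\pconn\leq\pexp$, and the reverse inequality is trivial.
\end{proof}

\subsection{Long sausages are rare}

Fix $p\in(0,1]$, a finite connected subgraph $\Lambda$, and vertices $x,y$ of $\Lambda$. On the event $x\lr y$, all simple open paths from $x$ to $y$ cross the pivotal edges in the same order and in the same direction. We call the resulting sequence of oriented edges $\Pi=(e_1,\ldots,e_N)$ the \textbf{pivotal sequence} from $x$ to $y$. Let $b_{i-1}$ be the tail and $a_i$ the head of $e_i$, and put $a_0=x$ and $b_N=y$. For $0\leq i\leq N$, the $i$th \textbf{sausage} is the part of the connection between $a_i$ and $b_i$, and its \textbf{span} is $s_i:=d(a_i,b_i)$.

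Let $\sigma$ and $\sigma'$ be finite sequences of oriented edges. We write $a(\sigma)$ for the head of the last edge of $\sigma$ and $b(\sigma')$ for the tail of the first edge of $\sigma'$, with $a(\emptyset)=x$ and $b(\emptyset)=y$. Denoting concatenation by juxtaposition, we define the events
\begin{align*}
\mathscr A(\sigma,\sigma')&:=\{x\lr y\text{ and }\Pi=\sigma\sigma'\},\\
\mathscr B(\sigma,\sigma')&:=\{x\lr y\text{ and }\Pi=\sigma\sigma''\sigma'\text{ for some, possibly empty, }\sigma''\}.
\end{align*}

\begin{lemma}\label{lem:key}
For all $\sigma$ and $\sigma'$ we have
\[
\P_p^\Lambda(\mathscr A(\sigma,\sigma'))\leq\tau_p\bigl(a(\sigma),b(\sigma')\bigr)\,\P_p^\Lambda(\mathscr B(\sigma,\sigma')).
\]
\end{lemma}

\begin{proof}
Write $a=a(\sigma)$ and $b=b(\sigma')$. We may assume that $\sigma\sigma'$ consists of distinct edges of $\Lambda$, since otherwise both events are empty. Let $e$ be the last edge of $\sigma$ and $e'$ the first edge of $\sigma'$, when these exist, and let $\omega^\circ$ be the configuration with these edges removed. Let $A$ be the cluster of $x$ in $\omega^\circ$ if $\sigma\neq\emptyset$, and let $A=\emptyset$ otherwise. Similarly, let $B$ be the cluster of $y$ in $\omega^\circ$ if $\sigma'\neq\emptyset$, and let $B=\emptyset$ otherwise. Let $\mathcal F$ be the $\sigma$-algebra generated by $A$, $B$, and the states of all edges with an endpoint in $A\cup B$. Conditional on $\mathcal F$, the configuration on the graph $\Lambda'$ obtained by deleting $A\cup B$ from $\Lambda$ is Bernoulli-$p$ percolation.

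Let $\mathscr D\in\mathcal F$ be the event that the following hold:
\begin{enumerate}
\item $A$ and $B$ are disjoint and contain neither $a$ nor $b$.
\item If $\sigma\neq\emptyset$, then the tail of $e$ lies in $A$, the edge $e$ is open, and the pivotal sequence in $\omega^\circ$ from $x$ to the tail of $e$ is $\sigma$ with $e$ removed.
\item If $\sigma'\neq\emptyset$, then the head of $e'$ lies in $B$, the edge $e'$ is open, and the pivotal sequence in $\omega^\circ$ from the head of $e'$ to $y$ is $\sigma'$ with $e'$ removed.
\end{enumerate}
We have $\mathscr B(\sigma,\sigma')\subseteq\mathscr D$. On $\mathscr D$, the only open edge leaving $A$ is $e$ and the only open edge leaving $B$ is $e'$. Thus, on $\mathscr D$, we have $x\lr y$ if and only if $a\lr b$ in $\Lambda'$, and in that case $\Pi=\sigma\sigma''\sigma'$ where $\sigma''$ is the pivotal sequence from $a$ to $b$ in $\Lambda'$. By Menger's theorem, $\sigma''$ is empty only if there are two edge-disjoint open paths from $a$ to $b$ in $\Lambda'$ (which is trivially so when $a=b$). The BK inequality therefore gives
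\[
\P_p^\Lambda(\mathscr B(\sigma,\sigma')\mid\mathcal F)=\one_{\mathscr D}\,\tau_p^{\Lambda'}(a,b)
\qquad\text{and}\qquad
\P_p^\Lambda(\mathscr A(\sigma,\sigma')\mid\mathcal F)\leq\one_{\mathscr D}\,\tau_p^{\Lambda'}(a,b)^2.
\]
Since $\tau_p^{\Lambda'}(a,b)\leq\tau_p(a,b)$, the lemma follows by taking expectations.
\end{proof}

When we sum this inequality over $\sigma$ and $\sigma'$, we pay only for the number of events $\mathscr B(\sigma,\sigma')$ that can occur \emph{simultaneously}. We do not pay for the number of possible locations of the sausage, and so the volume growth of $G$ plays no role.

\begin{corollary}\label{cor:count}
Let $\mathcal S$ be a set of pairs $(\sigma,\sigma')$, each satisfying $d(a(\sigma),b(\sigma'))\geq r$. Suppose that every sequence of oriented edges has at most $m$ decompositions $\sigma\sigma''\sigma'$ with $(\sigma,\sigma')\in\mathcal S$. Then
\[
\P_p^\Lambda\bigl(\Pi=\sigma\sigma'\text{ for some }(\sigma,\sigma')\in\mathcal S\bigm|x\lr y\bigr)\leq m\,M_p(r).
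\]
\end{corollary}

\begin{proof}
Sum Lemma~\ref{lem:key} over $\mathcal S$ and use that $\sum_{(\sigma,\sigma')\in\mathcal S}\one_{\mathscr B(\sigma,\sigma')}\leq m\,\one(x\lr y)$.
\end{proof}

\subsection{Stretched-exponential decay}

We deduce Proposition~\ref{prop:stretched} from the following lemma by an iteration over scales in the manner of \cite{Men}.

\begin{lemma}\label{lem:step}
Let $k\geq1$ be an integer, let $r\geq1$, and suppose that $k^2M_q(r)\leq1/2$. Then
\[
M_p(2kr)\leq e^{-(q-p)k/2}M_q(r)\qquad\text{for every $0<p\leq q$.}
\]
\end{lemma}

\begin{proof}
Let $x,y$ be vertices of a finite connected subgraph $\Lambda$ with $d(x,y)\geq2kr$. On the event $x\lr y$ we have $d(x,y)\leq N+\sum_{i=0}^Ns_i$, so that if $N<k$ then some sausage has span at least $2r-1\geq r$. Apply Corollary~\ref{cor:count} to the set of pairs $(\sigma,\sigma')$ in which both sequences have length less than $k$ and $d(a(\sigma),b(\sigma'))\geq r$. A decomposition is determined by the two lengths, so we may take $m=k^2$. For every $0<p\leq q$ we obtain
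\[
\P_p^\Lambda(N<k\mid x\lr y)\leq k^2M_p(r)\leq\frac12,
\]
and hence $\E_p^\Lambda[N\mid x\lr y]\geq k/2$. Integrating \eqref{eq:russo} gives $\tau_p^\Lambda(x,y)\leq e^{-(q-p)k/2}M_q(r)$. We conclude by letting $\Lambda$ increase to $G$ and taking the supremum over $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stretched}]
Let $t_i=2^{2^i-1}$, so that $t_0=1$ and $t_{i+1}=2t_i^2$. Put $q_0=q$ and define
\[
k_i=kt_i,\qquad r_i=r_0k^it_i,\qquad q_{i+1}=q_i-\frac{4\log(2t_i)}{k_i}.
\]
Then $k_{i+1}=2t_ik_i$ and $r_{i+1}=2k_ir_i$. Since
\[
\sum_{i\geq0}\frac{4\log(2t_i)}{k_i}=\frac{4\log2}{k}\sum_{i\geq0}2^{i+1-2^i}\leq\frac{4\log 2}{k}\cdot 2.6<\frac8k,
\]
we have $q_i>q':=q-8/k$ for every $i$. We claim that $M_{q_i}(r_i)\leq1/(2k_i^2)$ for every $i$. This holds for $i=0$ by hypothesis, and if it holds for $i$ then Lemma~\ref{lem:step} gives
\[
M_{q_{i+1}}(r_{i+1})\leq\frac{1}{(2t_i)^2}\cdot\frac1{2k_i^2}=\frac1{2k_{i+1}^2}.
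\]

For large $i$ we have $r_{i+1}\leq t_{i+1}^2$, so that if $r_i\leq r\leq r_{i+1}$ then $M_{q'}(r)\leq1/(2t_i^2)=1/t_{i+1}\leq r^{-1/2}$. In particular, $m^2M_{q'}(4m^4)\leq1/2$ for all large integers $m$. A final application of Lemma~\ref{lem:step} yields $M_p(8m^5)\leq e^{-(q'-p)m/2}$ for all large $m$, and the proposition follows since $M_p$ is decreasing.
\end{proof}

\subsection{A positive density of pivotal edges}

To obtain linearly many pivotal edges we apply Corollary~\ref{cor:count} separately at each distance from $x$. The multiplicity $m$ is then large only where there are many pivotal edges nearby, and such places already contribute to $N$.

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Choose an integer $R\geq1$ such that
\begin{equation}\label{eq:R}
\sum_{s>R}(2s+1)^2s^2M_q(s)\leq\frac12.
\end{equation}
Let $n=d(x,y)$, and call $h(v):=d(x,v)$ the \textbf{height} of $v$. On the event $x\lr y$, let $I_i$ be the set of integers between $h(a_i)$ and $h(b_i)$ inclusive. We say that the $i$th sausage \textbf{covers} the elements of $I_i$. Note that $|h(a_i)-h(b_i)|\leq s_i$. Since $h(a_0)=0$, $h(b_N)=n$, and $|h(b_{i-1})-h(a_i)|\leq1$, every element of $\{0,\ldots,n\}$ is covered by some sausage.

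We call the $i$th sausage \textbf{short} if $s_i\leq R$, \textbf{crowded} if
\begin{equation}\label{eq:crowded}
|\{j\leq i:h(a_j)=h(a_i)\}|>s_i\qquad\text{or}\qquad|\{j\geq i:h(b_j)=h(b_i)\}|>s_i,
\end{equation}
and \textbf{exceptional} if it is neither short nor crowded.

The short sausages cover at most $(R+1)(N+1)$ integers in total. For the crowded sausages, let $m_u=|\{j:h(a_j)=u\}|$, so that $\sum_um_u=N+1$. If the first condition in \eqref{eq:crowded} holds and $u=h(a_i)$, then $s_i<m_u$ and hence $I_i\subseteq(u-m_u,u+m_u)$. Sausages satisfying this condition therefore cover at most $\sum_u2m_u=2(N+1)$ integers in total, and the same bound holds for the second condition. Writing $X$ for the number of elements of $\{0,\ldots,n\}$ covered by exceptional sausages, we have shown that
\begin{equation}\label{eq:cover}
n+1\leq(R+5)(N+1)+X.
\end{equation}

It remains to bound $X$. Fix integers $s>R$ and $u,v$. Let $\mathcal S$ be the set of pairs $(\sigma,\sigma')$ such that:
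\begin{enumerate}
\item $h(a(\sigma))=u$, $h(b(\sigma'))=v$, and $d(a(\sigma),b(\sigma'))=s$.
\item At most $s$ terms of the list consisting of $x$ and the heads of the edges of $\sigma$ have height $u$.
\item At most $s$ terms of the list consisting of the tails of the edges of $\sigma'$ and $y$ have height $v$.
\end{enumerate}
If there is an exceptional sausage with $s_i=s$, $h(a_i)=u$, and $h(b_i)=v$, then $\Pi=\sigma\sigma'$ for some $(\sigma,\sigma')\in\mathcal S$. In a decomposition $\sigma\sigma''\sigma'$ of any given sequence with $(\sigma,\sigma')\in\mathcal S$, the list in condition~2 must stop at one of its first $s$ terms of height $u$. There are thus at most $s$ choices for $\sigma$, and likewise at most $s$ choices for $\sigma'$. By Corollary~\ref{cor:count}, the conditional probability that such a sausage exists is at most $s^2M_p(s)\leq s^2M_q(s)$.

If a sausage of span $s$ covers $\ell$, then the heights of both its endpoints lie in $[\ell-s,\ell+s]$. Summing over $u$, $v$, and $s$ and using \eqref{eq:R}, we find that each $\ell$ is covered by an exceptional sausage with conditional probability at most $1/2$. Hence $\E_p^\Lambda[X\mid x\lr y]\leq(n+1)/2$, and \eqref{eq:cover} gives the claim with $c=1/(2R+10)$.
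\end{proof}

\section{Co-heredity and products}\label{sec:subgroups}

In this section we prove Proposition~\ref{prop:coheredity} and Theorem~\ref{thm:products}. Both rest on the familiar principle that two clusters coming close to each other infinitely often are merged by sprinkling; compare \cite{HPS} and the proof of \cite[Proposition 1.9]{HP}.

\begin{lemma}\label{lem:touch}
Let $0<p<q\leq1$, let $c>0$, and let $u,v\in V$. Suppose that there are vertices $x_n$ and $y_n$ with $x_n\to\infty$ and $\sup_nd(x_n,y_n)<\infty$ such that $\tau_p(u,x_n)\geq c$ and $\tau_p(v,y_n)\geq c$ for all $n$. Then $\tau_q(u,v)\geq c^2$.
\end{lemma}

\begin{proof}
Let $\gamma_n$ be a geodesic from $x_n$ to $y_n$. After passing to a subsequence we may assume that these paths are disjoint. By the Harris-FKG inequality and Fatou's lemma, the set $J$ of indices $n$ for which $u\lr x_n$ and $v\lr y_n$ in $G_p$ is infinite with probability at least $c^2$. Realize $G_q$ as the union of $G_p$ and an independent percolation of parameter $(q-p)/(1-p)$. The paths $\gamma_n$ are disjoint and have bounded length, so if $J$ is infinite then a.s.\ some $\gamma_n$ with $n\in J$ is open in this second percolation.
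\end{proof}

The conjugation argument in the next proof is modelled on the Mautner phenomenon for unitary representations.

\begin{proof}[Proof of Proposition~\ref{prop:coheredity}]
Since $H_1o\subseteq H_2o$, we have $\pconn(H_2;G)\leq\pconn(H_1;G)$ and $p_u(H_1;G)\leq p_u(H_2;G)$.

Suppose for contradiction that $\pconn(H_2;G)<p<q<\pconn(H_1;G)$. Then there exist $c>0$ and $g_n\in H_2$ such that $x_n:=g_no\to\infty$ and $\tau_p(o,x_n)\geq c$. Fix $z\in H_1$ and define
\[
w_n:=g_nzg_n^{-1}\in H_1\qquad\text{and}\qquad y_n:=g_nzo=w_nx_n.
\]
The automorphism $g_n$ maps $(o,zo)$ to $(x_n,y_n)$, while $w_n$ maps $(o,x_n)$ to $(w_no,y_n)$. It follows that $d(x_n,y_n)=d(o,zo)$, that $\tau_p(w_no,y_n)\geq c$, and that
\[
\tau_p(o,w_no)\geq\tau_p(o,x_n)\tau_p(x_n,y_n)\tau_p(y_n,w_no)\geq c^2\tau_p(o,zo).
\]
The right side is positive and does not depend on $n$. Since $\tau_p(o,\cdot)$ tends to zero on $H_1o$, the sequence $w_no$ takes only finitely many values, and so equals some fixed vertex $v$ along a subsequence. Lemma~\ref{lem:touch} gives $\tau_q(o,v)\geq c^2$. For $n$ in this subsequence we deduce that
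\[
\tau_q(o,zo)=\tau_q(x_n,y_n)\geq\tau_q(x_n,o)\tau_q(o,v)\tau_q(v,y_n)\geq c^4.
\]
As $z\in H_1$ was arbitrary and $H_1o$ is infinite, this contradicts $q<\pconn(H_1;G)$.

The second equality is contained in \cite[Proposition 1.9]{HP} for Cayley graphs, and we include the short proof in our setting. Let $p_u(H_1;G)<p<q\leq 1$, so that $c:=\inf_{z\in H_1}\tau_p(o,zo)>0$, and choose $z_n\in H_1$ with $z_no\to\infty$. For each $g\in H_2$ we have $d(z_no,z_ngo)=d(o,go)$ and $\tau_p(go,z_ngo)=\tau_p(o,g^{-1}z_ngo)\geq c$. Lemma~\ref{lem:touch} gives $\tau_q(o,go)\geq c^2$, so that $q\geq p_u(H_2;G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
We first claim that $p_u(B;G)\leq\pconn(A;G)$. Let $\pconn(A;G)<p<q\leq1$, and take $c>0$ and $a_n\in A$ with $a_no\to\infty$ and $\tau_p(o,a_no)\geq c$. For each $b\in B$ we have $\tau_p(bo,ba_no)\geq c$, and $ba_no=a_nbo$ is at distance $d(o,bo)$ from $a_no$. Lemma~\ref{lem:touch} gives $\tau_q(o,bo)\geq c^2$, which proves the claim.

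Applying Proposition~\ref{prop:coheredity} along subnormal chains for $A$ and $B$, and using Theorem~\ref{thm:LRO}, we obtain
\[
p_u(G)=p_u(\Gamma;G)=p_u(B;G)\leq\pconn(A;G)=\pconn(\Gamma;G)=\pconn(G)\leq p_u(G).
\]
The result now follows from Theorem~\ref{thm:sharp}.
\end{proof}

\section{The co-spectral radius in the non-uniqueness phase}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. Throughout, $G$ is a nonamenable unimodular transitive graph of degree $D$.

The proof of \cite[Lemma 4.1]{HP} uses cluster repulsion to attach a finite set of vertices to a pair of distinct clusters, and then transports mass to this set. We use the same device to transport a Poincar\'e inequality. The argument is an analogue of the known fact that a proper subgroup that is nonamenable and almost malnormal cannot be co-amenable, with cluster repulsion in the role of malnormality.

\subsection{Reduction to a Poincar\'e inequality}

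Let $\mathcal H$ be the real Hilbert space of measurable functions $F(\omega,x,K)$, where $x\in V$ and $K$ is a cluster of the configuration $\omega$, that are invariant under the diagonal action of $\Aut(G)$ and satisfy
\[
\|F\|^2:=\E\sum_KF(G_p,o,K)^2<\infty.
\]
This is essentially the space used in \cite{AFH}. From now on we omit the configuration from the notation. Define
\[
QF(x,K):=\frac1D\sum_{y\sim x}F(y,K)\qquad\text{and}\qquad\mathcal E(F):=\E\sum_K\sum_{y\sim o}\bigl(F(o,K)-F(y,K)\bigr)^2.
\]
By the mass-transport principle, $Q$ is a self-adjoint contraction on $\mathcal H$ and $\mathcal E(F)=2D\langle F,F-QF\rangle$.

\begin{prop}\label{prop:poincare}
If $G_p$ a.s.\ has either no infinite cluster or infinitely many, then there exists $C<\infty$ such that $\|F\|^2\leq C\mathcal E(F)$ for every $F\in\mathcal H$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:gap} given Proposition~\ref{prop:poincare}]
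If there is a unique infinite cluster, then $\tau_p$ is bounded below by the Harris-FKG inequality and so $\rho_p=1$. Otherwise the number of infinite clusters is a.s.\ $0$ or a.s.\ $\infty$, and Proposition~\ref{prop:poincare} gives
\[
|\langle F,QF\rangle|\leq\langle|F|,Q|F|\rangle\leq\Bigl(1-\frac1{2DC}\Bigr)\|F\|^2
\]
for every $F\in\mathcal H$. Thus $\|Q\|<1$. The unit vector $\delta(x,K):=\one(x\in K)$ satisfies $\langle\delta,Q^n\delta\rangle=\E[\tau_p(Z_0,Z_n)]$, so that $\rho_p\leq\|Q\|<1$.
\end{proof}

\subsection{Relativizing to a nonamenable forest}

The next lemma is a version of the averaging argument behind Schramm's bound \cite{Koz}.

\begin{lemma}\label{lem:transport}
Let $\eta$ be a random subgraph of $G$ that is a.s.\ either empty or has Cheeger constant at least $h>0$. Let $(f_i,W_i)_{i\in I}$ be a random countable collection of pairs, where $f_i:V\to\R$ and $W_i\subseteq V$ is finite and non-empty. Suppose that the joint law of $\eta$ and this unordered collection is $\Aut(G)$-invariant. Then
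\[
\E\Bigl[\one(o\in\eta)\sum_if_i(o)^2\Bigr]\leq\frac D{h^2}\,\E\sum_i\sum_{y:\{o,y\}\in\eta}\bigl(f_i(o)-f_i(y)\bigr)^2
\]
whenever the left side is finite.
\end{lemma}

\begin{proof}
Put $\phi_i(x)=\one(x\in\eta)f_i(x)^2$ and $\psi_i(x)=\sum_{y:\{x,y\}\in\eta}(f_i(x)-f_i(y))^2$. For each $i$, let each vertex $x$ distribute mass $\phi_i(x)$ equally among the points of $W_i$. The mass-transport principle gives
\begin{equation}\label{eq:transport}
\E\sum_i\phi_i(o)=\E\sum_i\frac{\one(o\in W_i)}{|W_i|}\sum_x\phi_i(x),
\end{equation}
and the same identity holds for $\psi_i$. In particular, $\sum_x\phi_i(x)<\infty$ a.s.\ for every $i$ with $o\in W_i$. For such $i$ the sets $\{\phi_i>t\}$ with $t>0$ are finite. Applying the isoperimetric inequality to these sets, integrating over $t$, and using Cauchy-Schwarz gives
\[
h\sum_x\phi_i(x)\leq\sum_{\{x,y\}\in\eta}|f_i(x)^2-f_i(y)^2|\leq\Bigl(\frac12\sum_x\psi_i(x)\Bigr)^{1/2}\Bigl(2D\sum_x\phi_i(x)\Bigr)^{1/2}.
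\]
Hence $\sum_x\phi_i(x)\leq Dh^{-2}\sum_x\psi_i(x)$. We conclude by inserting this into \eqref{eq:transport} and using the corresponding identity for $\psi_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
Fix $F\in\mathcal H$. All constants below are independent of $F$. If every cluster is finite, the claim is Lemma~\ref{lem:transport} with $\eta=G$ and one pair $(F(\cdot,K),K)$ for each cluster $K$. We may therefore suppose that there are infinitely many infinite clusters, so that $0<p<1$.

Let $\eta$ be the forest given by Theorem~\ref{thm:BLS}. Choose $h>0$ such that its Cheeger constant is at least $h$ with positive probability, and replace $\eta$ by the empty graph when this event fails. The law of $(G_p,\eta)$ remains invariant.

Consider the pairs $(T,K)$ in which $T$ is a component of $\eta$ and $K$ is a cluster not containing $T$. Since $T$ lies in a cluster other than $K$, Theorem~\ref{thm:repulsion} shows that the set $W_{T,K}$ of vertices of $T$ at minimal distance from $K$ is finite. Applying Lemma~\ref{lem:transport} to the pairs $(F(\cdot,K)\one_T,W_{T,K})$ and using invariance gives
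\begin{equation}\label{eq:others}
\E\Bigl[\one(x\in\eta)\sum_{K\neq K_x}F(x,K)^2\Bigr]\leq C_1\mathcal E(F)\qquad\text{for every $x\in V$.}
\end{equation}

We next claim that $\eta$ meets two different clusters with positive probability. If not, then on the event $\eta\neq\emptyset$ there is a.s.\ a unique cluster $K^*$ containing $\eta$. On this event, let each vertex $x\notin K^*$ distribute unit mass equally among the vertices of $K_x$ closest to $K^*$, of which there are finitely many by Theorem~\ref{thm:repulsion}. As there are infinite clusters other than $K^*$, some vertices receive infinite mass, contradicting the mass-transport principle. Thus there exist $u,v\in V$ such that the event
\[
\mathscr E:=\{u\in\eta,\ v\in\eta,\ K_u\neq K_v\}
\]
has probability $\alpha>0$.

Let $g(x):=(\sum_KF(x,K)^2)^{1/2}$. On $\mathscr E$ we can compare $F(u,K_u)$ with $F(v,K_u)$ to get
\[
g(u)^2\leq\sum_{K\neq K_u}F(u,K)^2+2\sum_{K\neq K_v}F(v,K)^2+2\sum_K\bigl(F(u,K)-F(v,K)\bigr)^2.
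\]
By Cauchy-Schwarz along a geodesic, the last sum has expectation at most $d(u,v)^2\mathcal E(F)$. Together with \eqref{eq:others} this yields
\begin{equation}\label{eq:onE}
\E[g(u)^2\one_{\mathscr E}]\leq C_2\mathcal E(F).
\end{equation}

To remove the indicator we use the spectral gap of the Bernoulli shift, which is standard (see e.g.\ \cite{LN}) and can also be read off from Lemma~\ref{lem:transport}. For each finite set of edges $S$, let $\chi_S=\prod_{e\in S}(\one(e\text{ open})-p)/\sqrt{p(1-p)}$. These functions form an orthonormal basis of $L^2(\P_p)$. Apply the lemma with $\eta=G$ to the deterministic collection indexed by non-empty $S$, in which $f_S(x)=\E[g(x)\chi_S]$ and $W_S$ is the set of endpoints of edges of $S$. Parseval's identity and the triangle inequality give
\begin{equation}\label{eq:var}
\Var g(o)\leq C_3\sum_{y\sim o}\E\bigl[(g(o)-g(y))^2\bigr]\leq C_3\mathcal E(F).
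\end{equation}
Since $g(u)$ and $g(o)$ have the same law, their common mean $\mu$ satisfies $\alpha\mu^2\leq2\E[g(u)^2\one_{\mathscr E}]+2\Var g(o)$. As $\|F\|^2=\mu^2+\Var g(o)$, the proposition follows from \eqref{eq:onE} and \eqref{eq:var}.
\end{proof}

\section{A one-ended example}\label{sec:example}

We finish by modifying the example of Lyons and Schramm \cite{LS}, attaching copies of $\Z^2$ to the hyperbolic plane along lines.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $\Sigma=\langle a,b,a',b'\mid[a,b][a',b']\rangle$ be the surface group of genus two, let
\[
\Gamma=\langle\Sigma,t\mid tat^{-1}=a\rangle\cong\Sigma*_{\langle a\rangle}\Z^2,
\]
and let $G$ be the Cayley graph of $\Gamma$ with respect to $a,b,a',b',t$. In any action of $\Gamma$ on a tree with finite edge stabilizers, the one-ended subgroups $\Sigma$ and $\Z^2$ each fix a vertex, and these vertices coincide since the two subgroups have infinite intersection. Thus $\Gamma$ is one-ended by Stallings' theorem. The subgroup $\langle a,t\rangle$ spans a copy of the square lattice, on which $\tau_p$ is bounded below for $p>1/2$. Hence $\pexp\leq1/2$.

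Now let $p=3/4$. The subgraph induced by $\Sigma$ is the self-dual tessellation of the hyperbolic plane by octagons with eight meeting at each vertex, which has Cheeger constant $\sqrt{32}$ \cite{HJL}. Let $G^*$ be its planar dual with all edges crossing an $a$-edge deleted. Each dual vertex loses two edges, so $G^*$ has Cheeger constant at least $\sqrt{32}-2>3$. Since a graph with Cheeger constant $h$ has $p_c\leq1/(1+h)$ \cite{BS}, we have $p_c(G^*)<1/4$.

The edges of $G^*$ that cross closed edges form a Bernoulli-$1/4$ percolation on $G^*$, and we claim that this contains a doubly-infinite simple path with positive probability. Otherwise none of its clusters contains two disjoint rays, so by Menger's theorem each vertex of an infinite cluster is separated from infinity by infinitely many single vertices. Any further independent thinning would then leave only finite clusters, contradicting $p_c(G^*)<1/4$.

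Such a dual path divides $\Sigma$ into two non-empty parts with no open edge and no $a$-edge between them. In particular, each part is a union of left cosets of $\langle a\rangle$. By Britton's lemma, a path in $G$ that leaves $\Sigma$ at a vertex $x$ can first return to $\Sigma$ only at a vertex of $x\langle a\rangle$. The two parts are therefore not connected in $G_p$, whatever the states of the edges outside $\Sigma$.

Fix $u,v\in\Sigma$ that are separated in this way with positive probability. Independently of the edges within $\Sigma$, there is a positive probability that $u$ and $v$ are both joined to infinity through the half-planes $\{ua^it^j:j\geq1\}$ and $\{va^it^j:j\geq1\}$ respectively. Thus $G_p$ has at least two infinite clusters with positive probability, and $p_u\geq3/4$.
\end{proof}

\end{document}
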